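\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\HT}{HT}
\newcommand{\ol}{\overline}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
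\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}_{\log}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}_{\mathrm{dR},\log}}

\title{Period images have Baily--Borel models at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Baily--Borel compactification of every geometric period image has a canonical projective model at every finite place, with no hypothesis on the prime or on the reduction of the family. The same holds for every Shimura variety. This comes from a local result on de Rham local systems: the sections of powers of the Griffiths bundle which are integral for the Hodge--Tate lattice form a finitely generated ring. The model is functorial and has an extension property, and the CM points have only finitely many reductions on it.
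\end{abstract}

\section{Introduction}

The theorem of Baily and Borel \cite{BB} says that the automorphic forms on a Shimura variety form a finitely generated ring, whose $\Proj$ is a compactification. The same is now known for the image of any period map, with sections of powers of the Griffiths bundle in the role of automorphic forms \cite{BBT,BFMT}. For $\cA_g$, Faltings and Chai \cite{FC} proved an arithmetic refinement: \textit{the ring of integral Siegel modular forms is finitely generated over $\Z$.} Both the statement and its proof use the fact that the universal family extends over $\Z$.

Our aim is to find such a refinement for arbitrary period images, where the family may have bad reduction, and for Shimura varieties, where there may be no family. Let $X$ be a smooth quasiprojective variety over a number field $E$, with $\Z_p$-local systems $\V_p$ of one of the following two kinds.
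\begin{enumerate}
\item[(a)] There is a smooth projective morphism $f:Z\to X$, and $\V_p=R^wf_*\Z_p/\text{torsion}$. We assume that the local monodromy at infinity is unipotent, as is always the case on a finite \'etale cover.
\item[(b)] $X$ is a Shimura variety of neat level for a group $G$, and $\V_p(1)$ is attached to a stable lattice in $\Lie G^{\mathrm{ad}}$.
\end{enumerate}
Let $\ol X$ be a projective log-smooth compactification and let $L$ be the Griffiths bundle on it. We set $Y=\Proj\bigoplus_{a\geq0}H^0(\ol X,L^a)$. This is the Baily--Borel compactification of the Stein factorization of the period map in case (a), and of $X$ in case (b). In case (a) we call $x\in X(\ol\Q)$ a \textit{CM point} if an open subgroup of the Galois group acts on $\V_{p,x}$ through a torus.

\begin{thm}\label{global}
For every prime $p$ and every place $v\mid p$ of $E$, the variety $Y$ has a normal projective model $\cY$ over $\cO_{E_v}$, functorial in $(X,\V_p)$, on which a power of the Griffiths bundle extends to an ample line bundle. The CM points of $X$ have only finitely many reductions on $\cY$. In case (b), the special subvarieties of $X$ also have only finitely many reductions.
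\end{thm}

Here the reduction of a subvariety is the set of reductions of the points of its closure. Canonical integral models of period images and of exceptional Shimura varieties were constructed for sufficiently large $p$ in \cite{BST}; see also \cite{MY}. At the remaining primes, Bakker and Tsimerman \cite{BT} construct models by alterations and blowups, which depend on many choices. For Shimura varieties of Hodge type, models of the kind considered here are due to Scholze \cite{Sch} and Pilloni--Stroh \cite{PS}.

Theorem \ref{global} follows from a local statement which gives a formula for $\cY$. Let $K/\Q_p$ be a finite extension with residue field $k$, and let $C$ be the completion of $\ol K$. Let $X/K$ be smooth and connected, with projective log-smooth compactification $\ol X$. Let $\V$ be a de Rham $\Z_p$-local system on $X$, free of rank $r$, with unipotent geometric monodromy along the boundary. It determines a filtered vector bundle $(\cV,F^\bullet)$ on $\ol X$. After a Tate twist, $F^0=\cV$ and $F^{w+1}=0$ for some $w$. We set
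\[
L=\bigotimes_{i=1}^w\det F^i,\qquad
\Lambda=\Big(\bigotimes_{i=1}^w{\textstyle\bigwedge^{\rk F^i}}\V\Big)(c),\qquad
c=\sum_{i=1}^w\sum_{j\geq i}j\,\rk\gr^j\cV .
\]
For $x\in X(\ol K)$, the weight zero part of the Hodge--Tate decomposition of $\Lambda_x\otimes C$ is the line $L_x\otimes C$. Let $\HT:\Lambda_x\to L_x\otimes C$ be the projection. The \textit{Hodge--Tate norm} on $L_x\otimes C$ is the norm whose unit ball is the $\cO_C$-span of $\HT(\Lambda_x)$. It induces a norm on each power of this line. We define the \textit{ring of integral forms} by
\[
A=\bigoplus_{a\geq 0}A_a,\qquad A_a=\{s\in H^0(\ol X,L^a):\ \|s(x)\|\leq1\text{ for all }x\in X(\ol K)\}.
\]
Finally, we say that $x\in X(\ol K)$ has \textit{type at most $e$} if an open subgroup of the Galois group acts on $\V_x\otimes\Q_p$ through a connected reductive group $H$ such that $\Lie H$ has at most $e$ positive Hodge--Tate weights, counted with multiplicity.

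\begin{thm}\label{main}
Assume that $L$ is semiample on $\ol X$.
\begin{enumerate}
\item The $\cO_K$-algebra $A$ is finitely generated, and $\cY=\Proj A$ is a normal projective model of $Y=\Proj\bigoplus_aH^0(\ol X,L^a)$. If $a$ is sufficiently divisible, then for each $x\in X(\ol K)$ there is an $s\in A_a$ with $\|s(x)\|=1$.
\item Let $\cT$ be a normal scheme, flat and of finite type over $\cO_K$, and let $g:\cT_K\to X$ be a morphism. Then $\cT_K\to Y$ extends to $\cT\to\cY$ if and only if a positive power of $g^*L$ extends to a line bundle on $\cT$ whose fiber at each point of $\cT(\cO_{\ol K})$ is the unit ball of the Hodge--Tate norm.
\item The ring $A$ does not depend on $\ol X$. If $(X_1,\V_1)$ and $(X_2,\V_2)$ are as above, any morphism $f:X_1\to X_2$ with $f^*\V_2\cong\V_1$ induces a finite morphism $\cY_1\to\cY_2$.
\item For each $e\geq0$ there is a closed subset $Z_e\subset\cY_k$ of dimension at most $e$ which contains the reduction of every point of type at most $e$.
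\end{enumerate}
\end{thm}

\begin{remark}\leavevmode
\begin{enumerate}
\item The proof combines two known ideas. The first is Scholze's \cite{Sch}: the Hodge--Tate periods give sections of $L$ modulo $p$, his substitutes for the Hasse invariant. The second is Witaszek's mixed characteristic version \cite{W} of Keel's semiampleness theorem \cite{Keel}. It takes the place of the moduli space of abelian varieties in \cite{Sch,PS}. Norms coming from Hodge--Tate theory were also used in \cite{PST} to define heights.
\item Since $\cY$ is projective, Theorem \ref{global} gives an integral form which has norm $1$ at every CM point. In particular, all CM points lie in a single affinoid of $Y$.
\item These results fall short of what one would most like, namely finite generation for the de Rham lattice, which is what the conjecture of Pappas--Rapoport \cite{PR} calls for. The two lattices give different models. On a modular curve, the ordinary points and the points of bad reduction have $\Q_p$-rational Hodge--Tate periods, and they reduce to a finite subset of $\cY$. So $\cY$ is not the model of \cite{BST}, and it does not detect good reduction. We prove nothing here about the independence of $\ell$ asked for in \cite{BT}.
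\end{enumerate}
\end{remark}

\section{Background}

We keep the notation of Theorem \ref{main}. A \textit{model} is a separated scheme which is flat and of finite type over $\cO_K$.

\subsection{Integral models}

\begin{lemma}\label{integral}
Let $\cX$ be a normal model and let $\Omega\subset\cX_K$ be a dense open subset.
\begin{enumerate}
\item Every point of $\cX(\ol k)$ lifts to a point of $\cX(\cO_{\ol K})$ whose generic point lies in $\Omega$.
\item Let $\fU$ be an open subset of the $p$-adic completion of $\cX$, and let $u$ be a function on its rigid fiber $U$. If $|u|\leq1$ on $U(\ol K)\cap\Omega(\ol K)$, then $u\in\cO(\fU)$. Likewise, a function on $\cX_K$ which is bounded by $1$ on $\cX(\cO_{\ol K})\cap\Omega(\ol K)$ extends to $\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\cX=\Spec R$ and that $\fU$ is its completion. The set $U(\ol K)\cap\Omega(\ol K)$ is $p$-adically dense in $U(\ol K)$. By flatness, the reduction map $U(\ol K)\to\cX(\ol k)$ is surjective, and its fibers are open. This gives the first claim.

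For the second, density gives $|u|\leq 1$ on all of $U(\ol K)$. So $u$ is power-bounded, and hence integral over $\hat R$ \cite[\S\S6.2.3, 6.3.4]{BGR}. Since $R$ is excellent, $\hat R$ is normal, and so $u\in\hat R$. Finally, an element of $R[1/p]$ whose image lies in $\hat R$ lies in $R$, because $R/p^j=\hat R/p^j$ for all $j$.
\end{proof}

We use the following case of the main theorem of \cite{W}.

\begin{theorem}[Witaszek]\label{witaszek}
Let $\cX$ be a projective $\cO_K$-scheme and let $\cM$ be a line bundle on it. If $\cM$ is semiample on $\cX_K$ and on $\cX_k$, then it is semiample on $\cX$.
\end{theorem}

\subsection{Hodge--Tate periods}

We recall what we need from Diao--Lan--Liu--Zhu \cite[\S\S2.2--2.4, 3.2, 3.4]{DLLZ}. On de Rham local systems with unipotent geometric monodromy along the boundary, $\V\mapsto\cV$ is a tensor functor to vector bundles on $\ol X$ equipped with a logarithmic connection with nilpotent residues and a Griffiths transverse filtration by subbundles. On the pro-Kummer \'etale site of $\ol X$ there is an isomorphism
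\begin{equation}\label{comparison}
\widehat\V\otimes\OB\cong\cV\otimes\OB
\end{equation}
which respects filtrations and connections. Over $X$ the construction commutes with pullback \cite{LZ}, so at a point of $X$ it is Fontaine's. The sheaf $\OC=\gr^0\OB$ is locally a polynomial algebra over the completed structure sheaf $\widehat\cO$, and $\widehat\cO$ is the kernel of its Higgs field.

Thus $\cV$ is Deligne's canonical extension of $\cV|_X$. Canonical extensions with nilpotent residues commute with morphisms of log-smooth pairs, and a subbundle is determined by its restriction to $X$. Hence $L$ commutes with such morphisms.

\begin{lemma}\label{HT}
There is a surjection $\widehat\Lambda\otimes\widehat\cO\to L\otimes\widehat\cO$ on the pro-Kummer \'etale site of $\ol X$ which induces $\HT$ at each point of $X(\ol K)$.
\end{lemma}

\begin{proof}
Let $\cW$ be the filtered bundle attached to $\Lambda$. By the choice of $c$ we have $F^1\cW=0$ and $F^0\cW=L$. Taking $\gr^0$ of \eqref{comparison} for $\Lambda$ gives an isomorphism of Higgs modules
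\[
\widehat\Lambda\otimes\OC\cong\bigoplus_{j\leq0}\gr^j\cW\otimes\OC(-j).
\]
The Higgs field of $\gr\cW$ lowers $j$. So the projection to $L\otimes\OC$ is a map of Higgs modules when $L$ is given the zero Higgs field. Passing to the kernels of the Higgs fields gives the required map. It is surjective because it becomes so after the faithfully flat extension $\widehat\cO\to\OC$.
\end{proof}

\subsection{Periods of points with small monodromy}

Let $m=\rk\Lambda$. A point $x\in X(\ol K)$ and a basis $\lambda_1,\dots,\lambda_m$ of $\Lambda_x$ determine a \textit{period}
\[
\xi=[\HT(\lambda_1):\dots:\HT(\lambda_m)]\in\bP^{m-1}(C).
\]
Its reduction $\ol\xi\in\bP^{m-1}(\ol k)$ depends only on $x$ and on the basis modulo $p$.

\begin{lemma}\label{orbits}
For each $e$ there is a closed subset $W_e\subset\bP^{m-1}_{\F_p}$ of dimension at most $e$ which contains $\ol\xi$ for every point $x$ of type at most $e$ and every basis of $\Lambda_x$.
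\end{lemma}

\begin{proof}
Let $K_1$ be the compositum of all extensions of $\Q_p$ of degree at most $r!$. It is finite over $\Q_p$. Let $k_1$ be its residue field.

Let $H$ be as in the definition of the type of $x$. Ignoring the Tate twist, we regard $\Lambda_x\otimes\Q_p$ as a representation of $H$. The Hodge--Tate grading is a tensor functor, so on $\V_x\otimes C$ it is given by a cocharacter $\mu$ of $H_C$. The line $\xi\subset(\Lambda_x\otimes C)^\vee$ is an extreme weight space of $\mu$. It is therefore stabilized by one of the two parabolic subgroups of $H_C$ attached to $\mu$. Hence the orbit $O=H_C\cdot\xi$ is closed, and $\dim O\leq e$.

We claim that $O$ is defined over $K_1$. Let $T\subset H$ be a maximal torus over $\Q_p$. Its weights on $\V_x$ generate its character group, and there are at most $r$ of them. The Galois group permutes them, so $T$ splits over $K_1$. Now $\mu$ is $H(C)$-conjugate to a cocharacter of $T_{K_1}$. The corresponding weight line is a $K_1$-point of $O$, which proves the claim.

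Next, $O$ is the orbit of a highest weight line for $H_C^{\mathrm{der}}$, and its degree depends only on this group and the weight. There are finitely many conjugacy classes of connected semisimple subgroups of $\GL_{r,C}$. Each has finitely many weights on $(\Lambda_x\otimes C)^\vee$. Thus $\deg O\leq\delta$ for a constant $\delta$ independent of $x$.

The closure of $O$ in $\bP^{m-1}_{\cO_{K_1}}$ is flat. Its special fiber contains $\ol\xi$, has pure dimension $\dim O$, and has degree at most $\delta$. Over the finite field $k_1$ there are only finitely many effective cycles of degree at most $\delta$ in $\bP^{m-1}$. We take $W_e$ to be the union of the images of those of dimension at most $e$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $X'\to X$ be a connected Galois \'etale cover, with group $\Gamma$, on which $\Lambda/p$ is trivial. Fix a basis of $\Lambda/p$ on $X'$. Let $\ol X'$ be the normalization of $\ol X$ in $X'$. We also write $L$ for its pullback to $\ol X'$. For $x\in X'(\ol K)$, we let $\lambda_1,\dots,\lambda_m$ denote any basis of $\Lambda_x$ which lifts the fixed one. This gives a well defined point $\ol\xi(x)\in\bP^{m-1}(\ol k)$.

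The periods $\HT(\lambda_i)$ are defined only on an infinite cover. We first show that their powers can be approximated locally on $\ol X'$ itself.

\begin{proposition}\label{approx}
There are an integer $n\geq1$, a finite affinoid cover $\{U_\alpha\}$ of the analytification of $\ol X'$, and sections $s_{\alpha,1},\dots,s_{\alpha,m}$ which generate $L^n$ on $U_\alpha$, such that
\begin{equation}\label{estimate}
\big\|s_{\alpha,i}(x)-\HT(\lambda_i)^{\otimes n}\big\|\leq|p|
\end{equation}
for all $i$ and all $x\in U_\alpha(\ol K)\cap X'(\ol K)$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Cover $\ol X$ by finitely many affinoids, on each of which $L$ is trivial and there is a toric chart for the log structure. Let $U$ be a connected component of the preimage in $\ol X'$ of one of them, and let $\omega$ be a generator of $L$ on $U$.

Let $U_j\to U$ be the finite Kummer \'etale cover obtained by adjoining the $j!$-th roots of unity, the $j!$-th roots of the coordinates, and a basis of $\Lambda/p^j$ lifting the fixed one. Then $\widetilde U=\varprojlim U_j$ is log affinoid perfectoid, and $\varinjlim\cO(U_j)$ is dense in $\widehat\cO(\widetilde U)$ \cite[\S\S5.3, 5.4, 6.1]{DLLZ2}.

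By Lemma \ref{HT}, the tautological basis of $\Lambda$ on $\widetilde U$ maps to sections $t_1\omega,\dots,t_m\omega$, where the functions $t_i\in\widehat\cO(\widetilde U)$ generate the unit ideal. So there is an $\epsilon>0$ with $\max_i|t_i|\geq\epsilon$ at every point of $\widetilde U(C)$. Choose $j$ and $t_i'\in\cO(U_j)$ such that $|t_i-t_i'|\leq|p|\epsilon$ everywhere.

\medskip\noindent
\emph{Step 2.} Let $n$ be the degree of $U_j\to U$, and let $u_i$ be the norm of $t'_i$. Since $U$ is normal, $u_i\in\cO(U)$.

Take $x\in U(\ol K)\cap X'(\ol K)$. Write $\HT(\lambda_i)=\tau_i\,\omega(x)$, and put $\rho=\max_i|\tau_i|$. Then $\rho=\|\omega(x)\|^{-1}$ does not depend on the basis, and $\rho\geq\epsilon$. The cover $U_j\to U$ is \'etale over $x$, so $x$ has $n$ preimages $y\in U_j(\ol K)$. Each of them lifts to a point $\tilde y\in\widetilde U(C)$. The basis of $\Lambda_x$ given by $\tilde y$ is congruent to $(\lambda_i)$ modulo $p$. Therefore $|t_i(\tilde y)-\tau_i|\leq|p|\rho$, and so $|t'_i(y)-\tau_i|\leq|p|\rho$. Multiplying over $y$ gives
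\[
|u_i(x)-\tau_i^n|\leq|p|\rho^n .
\]
This is \eqref{estimate} for the sections $u_i\omega^n$. It also shows that $\max_i|u_i(x)|=\rho^n\geq\epsilon^n$. By continuity the lower bound holds on all of $U(\ol K)$, so these sections generate $L^n$ on $U$.

\medskip\noindent
\emph{Step 3.} The estimate \eqref{estimate} is preserved when the sections are raised to a power. We may therefore take the same $n$ for all of the finitely many $U$.
\end{proof}

\begin{proposition}\label{model}
There are a normal projective model $\cX$ of $\ol X'$, a line bundle $\cM$ on $\cX$ extending $L^n$, and a morphism $h:\cX_k\to\bP^{m-1}_k$, with the following properties.
\begin{enumerate}
\item For $x\in X'(\ol K)\subset\cX(\cO_{\ol K})$, the lattice $x^*\cM$ is the unit ball of the Hodge--Tate norm.
\item We have $h^*\cO(1)\cong\cM|_{\cX_k}$. The morphism $h$ sends the reduction of $x\in X'(\ol K)$ to $[n]\,\ol\xi(x)$, where $[n]$ raises each coordinate to the $n$-th power.
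\item The line bundle $\cM$ is semiample.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U_{\alpha,i}\subset U_\alpha$ be the rational subdomain on which $|s_{\alpha,l}|\leq|s_{\alpha,i}|$ for all $l$. These subdomains cover $U_\alpha$, and $s_{\alpha,i}$ generates $L^n$ on $U_{\alpha,i}$. By \eqref{estimate} we have $\|s_{\alpha,i}\|=1$ at the points of $U_{\alpha,i}$ which lie in $X'$.

Start with any projective model of $\ol X'$. After a blowup in its special fiber, each $U_{\alpha,i}$ is the rigid fiber of an open subset $\fU_{\alpha,i}$ of the completion \cite[Lemma 4.4]{BL}. This remains true for the normalization, which we call $\cX$. The $\fU_{\alpha,i}$ cover the completion of $\cX$.

At the points of $U_{\alpha,i}\cap U_{\beta,j}$ which lie in $X'$, we have
\[
\left|\frac{s_{\beta,j}}{s_{\alpha,i}}\right|=1,\qquad
\left|\frac{s_{\alpha,l}}{s_{\alpha,i}}\right|\leq1,\qquad
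\left|\frac{s_{\alpha,l}-s_{\beta,l}}{p\,s_{\alpha,i}}\right|\leq1,
\]
the last by \eqref{estimate}. We apply Lemma \ref{integral} to each of these. The first shows that $s_{\beta,j}/s_{\alpha,i}$ is a unit on $\fU_{\alpha,i}\cap\fU_{\beta,j}$. So the $s_{\alpha,i}$ are local generators of a formal line bundle with rigid fiber $L^n$. By formal and rigid GAGA, this is the completion of a line bundle $\cM$ extending $L^n$, and $\cM$ satisfies (1).

The second estimate shows that each $s_{\alpha,l}$ is a section of $\cM$ on $\fU_{\alpha,i}$. The third shows that, for fixed $l$, these sections agree modulo $p$ on overlaps. They therefore glue to sections $\ol s_1,\dots,\ol s_m$ of $\cM|_{\cX_k}$. These generate, since $\ol s_i$ does so on $\fU_{\alpha,i}$. Let $h$ be the morphism which they define. Then (2) follows from \eqref{estimate}.

Finally, $\cM$ is globally generated on $\cX_k$, and it is semiample on $\cX_K$ by hypothesis. So (3) follows from Theorem \ref{witaszek}.
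\end{proof}

We now prove the four parts of Theorem \ref{main}.

\medskip\noindent
\emph{Part 1.} Let $B=\bigoplus_aH^0(\ol X,L^a)$ and $B'=\bigoplus_aH^0(\ol X',L^a)$. Since $L$ is semiample, these are finitely generated normal domains over $K$. Let $A'\subset B'$ be the ring of integral forms on $\ol X'$. By Proposition \ref{model}(1) and Lemma \ref{integral}, its $n$-th Veronese subring is
\[
A'^{(n)}=\bigoplus_{a\geq0}H^0(\cX,\cM^a).
\]
This is finitely generated over $\cO_K$, because $\cM$ is semiample. It also follows that every homogeneous element of $B'$ has bounded norm, so that $A'[1/p]=B'$ and $A[1/p]=B$.

The $n$-th power of a homogeneous element of $A'$ lies in $A'^{(n)}$. Hence $A'$ is integral over $A'^{(n)}$, and its fraction field is a finite extension of that of $A'^{(n)}$. By excellence, $A'$ is finite over $A'^{(n)}$. Since $A=A'^\Gamma$, the ring $A$ is finitely generated by Noether's theorem on invariants.

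The integral closure of $A$ in $B$ is graded. A homogeneous element of it satisfies a homogeneous monic equation whose coefficients have norm at most $1$, and so it has norm at most $1$. Thus $A$ is normal, and $\cY$ is a normal projective model of $Y$.

Let $a$ be a multiple of $n$ such that $\cM^{a/n}$ is globally generated and $A^{(a)}$ is generated by $A_a$ over $A_0$. This holds for all sufficiently divisible $a$. Given $x\in X(\ol K)$, choose a lift $x'\in X'(\ol K)$ and a form $s'\in A'_a$ with $\|s'(x')\|=1$. Then $s'$ is a root of
\[
\prod_{\gamma\in\Gamma}(T-\gamma s')=T^{|\Gamma|}+b_1T^{|\Gamma|-1}+\dots+b_{|\Gamma|},\qquad b_i\in A_{ia}.
\]
So some $b_i$ has norm $1$ at $x$. As $b_i$ is a homogeneous polynomial in elements of $A_a$, some element of $A_a$ has norm $1$ at $x$. This proves Part 1. In particular, $\cO_\cY(a)$ is an ample line bundle whose fiber at $x$ is the unit ball of $L^a_x$.

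\medskip\noindent
\emph{Part 2.} If the morphism extends, the pullback of $\cO_\cY(a)$ is a line bundle of the required kind. Conversely, let $\cN$ be such a line bundle. Replacing it by a power, we may assume that it extends $g^*L^a$, with $a$ as in Part 1 and $L^a$ globally generated. By Lemma \ref{integral}, the elements of $A_a$ pull back to sections of $\cN$ on $\cT$. They generate $\cN$ on $\cT_K$. They also generate it at each point of $\cT(\ol k)$, since such a point lifts to an integral point, where one of them has norm $1$. So they define a morphism $\cT\to\Proj A^{(a)}=\cY$.

\medskip\noindent
\emph{Part 3.} Any two log-smooth compactifications are dominated by a third, and $L$ commutes with pullback. So $B$ does not depend on $\ol X$, and neither does $A$. We may therefore assume that $f$ extends to $\ol X_1\to\ol X_2$. Then $f^*L_2\cong L_1$, compatibly with the norms, and we obtain a graded map $f^*$ between the rings of integral forms.

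Take $a$ as in Part 1 for both varieties. By Lemma \ref{integral}(1), each closed point of $\cY_1$ is the reduction of some $x\in X_1(\ol K)$. There is an integral form of degree $a$ on $X_2$ with norm $1$ at $f(x)$. Hence the pullbacks of such forms generate $\cO_{\cY_1}(a)$. They define a morphism $\cY_1\to\cY_2$ under which $\cO_{\cY_2}(a)$ pulls back to the ample bundle $\cO_{\cY_1}(a)$. This morphism is therefore finite.

\medskip\noindent
\emph{Part 4.} By Part 1 and Lemma \ref{integral}(1), the elements of $A_a$ generate $\cM^{a/n}$ at every closed point of $\cX$. They define a morphism $\phi:\cX\to\cY$ with $\phi^*\cO_\cY(a)\cong\cM^{a/n}$. Let $W_e$ be as in Lemma \ref{orbits}, and set
\[
Z_e=\phi\big(h^{-1}([n]W_e)\big).
\]
This is closed. By Proposition \ref{model}(2), it contains the reduction of every point of type at most $e$.

The bundle $\cM$ is trivial on each fiber of $h$, and these fibers are projective. So $\phi$ maps each of them to a finite set. It follows that the image of $h^{-1}([n]W_e)$ in $\cY_k\times\bP^{m-1}_k$ has finite fibers over $[n]W_e$. This image thus has dimension at most $e$, and it surjects onto $Z_e$. The proof of Theorem \ref{main} is complete.\qed

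\section{Proof of Theorem \ref{global}}

We apply Theorem \ref{main} to each connected component of $X_{E_v}$. In case (a), the local system $\V_p$ is de Rham and $\cV|_X$ is the Gauss--Manin bundle with its Hodge filtration \cite[Theorem 1.1]{DLLZ}. By \cite{BFMT}, the canonical extension of the Griffiths bundle of a polarizable integral variation of Hodge structures with unipotent local monodromy is semiample. In case (b), the local system $\V_p$ is de Rham \cite[Theorem 1.2]{LZ}, and $\cV$ is the canonical extension of the corresponding automorphic bundle \cite[\S5]{DLLZ}. Up to torsion, $L$ is then the square of the log-canonical bundle, which is pulled back from an ample bundle on the Baily--Borel compactification \cite[Proposition 3.4]{Mum}. So the hypothesis of Theorem \ref{main} holds in both cases, and Parts 1 and 3 give the model $\cY$.

A CM point has type at most $0$. Its reduction therefore lies in the finite set $Z_0(\ol k)$.

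Finally, let $S$ be a geometrically irreducible special subvariety of dimension $e$ in case (b). It arises from a Shimura subdatum, with group $H$ say. By the functoriality of canonical models, at each point of $S$ an open subgroup of the Galois group acts on $\V_p(1)$ through the image of $H_{\Q_p}$. The comparison just quoted, applied to the subdatum, shows that $\Lie H$ has $e$ positive Hodge--Tate weights. Adjoining the scalars to account for the twist, we see that every point of $S$ has type at most $e$.

Consider the closure of $S$ in $\cY$, over the integers of a finite extension of $E_v$ over which $S$ is defined. Its geometric special fiber has pure dimension $e$. By Lemma \ref{integral}(1), applied to the normalization of this closure, each closed point of that fiber is the reduction of a point of $S$. So the fiber is contained in $(Z_e)_{\ol k}$. As $\dim Z_e\leq e$, it is a union of irreducible components of $(Z_e)_{\ol k}$, and there are only finitely many such unions.\qed

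\end{document}
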